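\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\allowdisplaybreaks

\def\R{\mathbb R}
\def\grad{\nabla}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Rem}{Remark}
\newtheorem{Cor}{Corollary}

\begin{document}

\title{Payne's nodal line conjecture for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
According to Payne's conjecture, the nodal set of a second Dirichlet eigenfunction reaches the boundary. We prove this for the $p$-Laplacian on every bounded convex set in $\R^n$ when $p\ge C_0n$, with an absolute constant $C_0$. We then disprove it for simply connected plane domains: for every $p>3$ there is a star-shaped domain with analytic boundary in which all second eigenfunctions have a closed nodal line. Both proofs use comparison with cones, carried over from $p=\infty$ to finite $p$.
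\end{abstract}
\maketitle

{\small
\noindent{\bf Keywords:} nodal line conjecture, $p$-Laplacian, second eigenfunction, comparison with cones

\smallskip
\noindent{\bf 2020 MSC:} 35P30, 35J92, 35B05, 35B51}

\section{Introduction and statements}

This paper is about the zeros of second eigenfunctions of the Dirichlet problem
\begin{equation}\label{dir}
\begin{dcases}
-\Delta_p u=\lambda |u|^{p-2}u & \mbox{in }\Omega\\
u=0 & \mbox{on }\partial\Omega
\end{dcases}
\end{equation}
in a bounded domain $\Omega\subset\R^n$, $n\ge2$. Solutions are understood in the weak sense. A second eigenfunction belongs to the smallest eigenvalue $\lambda_2(\Omega)$ above the first one, $\lambda_1(\Omega)$. It changes sign, and its nodal set is $\{x\in\Omega: u(x)=0\}$. Payne's conjecture, made in \cite{P1} for $p=n=2$ (see also \cite[Problem 78]{Y}), asserts that the closure of this set meets $\partial\Omega$. Our first result concerns convex sets.

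\begin{Thm}\label{thm_convex}
There is an absolute constant $C_0$ with the following property. Let $p\ge C_0n$, let $\Omega\subset\R^n$ be bounded, open and convex, and let $u$ be a second eigenfunction of \eqref{dir}. If $x_+$ is a maximum point of $u$ and $z\in\partial\Omega$ is a boundary point nearest to $x_+$, then $u>0$ on the segment $[x_+,z)$ and in an open ball that touches $\partial\Omega$ at $z$.
\end{Thm}

No smoothness or symmetry is assumed, and $C_0$ does not depend on the shape of $\Omega$. The theorem applies to $-u$ as well.

\begin{Cor}\label{cor_payne}
For $p\ge C_0n$ Payne's conjecture is true in every bounded open convex subset of $\R^n$.
\end{Cor}

Indeed, let $0\in\Omega$. A nodal set that stays away from $\partial\Omega$ lies in $t\overline\Omega$ for some $t<1$. Then $u$ has only one sign in the connected set $\Omega\setminus t\overline\Omega$, whereas by Theorem \ref{thm_convex} it takes both signs there.

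For $p=2$ the conjecture was proved for convex plane domains by Melas \cite{Me} and Alessandrini \cite{Al}, after Payne \cite{P2} had treated symmetric ones. In higher dimensions Jerison \cite{Je} proved it for long thin convex sets. For $p\neq2$ the results known to us all need symmetry. Second eigenfunctions of a ball are not radial \cite{BDG,ADS}, and the closest earlier result is due to Bobkov and Kolonitskii \cite{BK}, who proved the conjecture in Steiner symmetric domains by polarization.

Some hypothesis on $\Omega$ is necessary. For $p=2$, M.~and T.~Hoffmann-Ostenhof and Nadirashvili \cite{HHN} found a plane domain with many holes and a closed nodal line. The number of holes was lowered to six in \cite{DGH} and to one in \cite{FL}. For $n\ge3$ there are counterexamples by Fournais \cite{Fo}, and contractible ones by Kennedy \cite{Ke}. In the plane this leaves simple connectedness as the natural hypothesis. Our second result shows that in the nonlinear case it is not sufficient.

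\begin{Thm}\label{thm_star}
For every $p>3$ there is a bounded star-shaped domain $\Omega\subset\R^2$ with real analytic boundary such that the nodal set of every second eigenfunction of \eqref{dir} is a compact subset of $\Omega$.
\end{Thm}

For all large $p$ the planar conjecture is therefore true for convex domains and false for star-shaped ones. The constant $C_0$ can be computed from the proof, but it is very large. We make no claim about convex sets for $p<C_0n$, or about simply connected ones for $p\le3$.

The method comes from the work of Esposito, Kawohl, Nitsch and Trombetti \cite{EKNT} on the Neumann problem for the $\infty$-Laplacian. They compare an eigenfunction with cones, which bounds it by the distance from its zero set. On convex sets they deduce the value of the first nontrivial eigenvalue, the position of the extrema and the absence of closed nodal domains. In the Dirichlet case $\lambda_2^{1/p}$ tends to the reciprocal of the largest radius of two disjoint equal balls in $\Omega$, see \cite{JL}, and the same reasoning suggests that each nodal domain nearly touches the boundary. A passage to the limit cannot finish the proof, because for finite $p$ a thin layer of the opposite sign might lie in between. We therefore use cones adapted to finite $p$, whose errors are controlled by $n/p$, and we cross that layer with one more cone.

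Section \ref{sec_cones} collects the consequences of comparison with cones. Theorem \ref{thm_convex} is proved in Section \ref{sec_convex}. Theorem \ref{thm_star} is obtained at the end of Section \ref{sec_star} by smoothing the slit disc of Proposition \ref{prop_slit}.

\section{Comparison with cones for finite $p$}\label{sec_cones}

From now on $p>n+1$. For a bounded open set $D$ we extend functions in $W^{1,p}_0(D)$ by zero. They are then exactly the continuous functions in $W^{1,p}(\R^n)$ that vanish outside $D$. We write
\[
f^\pm=\max\{\pm f,0\},\qquad Q(f)=\frac{\int|\grad f|^p\,dx}{\int|f|^p\,dx},
\]
and $B_r(x)$ for open balls, with $B_r=B_r(0)$. Besides the strong minimum principle for $p$-superharmonic functions we use the following known facts, in which $D$ is a bounded domain.

\begin{itemize}
\item[(F1)] $\lambda_1(D)$ is the minimum of $Q$ on $W_0^{1,p}(D)\setminus\{0\}$. The minimizers are the multiples of one positive eigenfunction, and all other eigenfunctions change sign \cite{Li}.
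\item[(F2)] There is a smallest eigenvalue $\lambda_2(D)>\lambda_1(D)$. It has a min-max characterization, which gives $\lambda_2(D)\le\max\{Q(f),Q(g)\}$ for all nonzero $f,g\in W^{1,p}_0(D)$ with $fg=0$, see \cite{JL,BF}.
\item[(F3)] Weak solutions of $-\Delta_pw=h$ with $w$ and $h$ bounded satisfy interior $C^{1,\alpha}$ estimates \cite{DiB,To}.
\item[(F4)] The critical points of a nonconstant $p$-harmonic function in a plane domain are isolated \cite{Ma}.
\end{itemize}
If $u$ is a sign-changing eigenfunction with eigenvalue $\lambda$, testing the equation with $u^\pm$ gives $Q(u^\pm)=\lambda$.

Throughout we set
\[
\beta=1-\frac{n}{p-1}\in(0,1),\qquad \kappa=\beta^{p-1}.
\]
Since $(\beta-1)(p-1)=-n$, a direct computation gives
\begin{equation}\label{cone}
-\Delta_p|x|^\beta=\kappa|x|^{-n-1}\qquad\mbox{for }x\ne0 .
\end{equation}

\begin{Lem}\label{lem_comp}
Let $0<s\le1$, $m>0$, $b\in\R$, and let $G\subset B_s(z)\setminus\{z\}$ be open. Suppose that $w\in C(\overline G)\cap W^{1,p}_{loc}(G)$ satisfies $-\Delta_pw\le\kappa m^{p-1}$ in $G$. If
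\[
w(x)\le b+m\Bigl(\frac{|x-z|}{s}\Bigr)^\beta
\]
on $\partial G$, then the same inequality holds in $G$.
\end{Lem}

\begin{proof}
Call the right hand side $\phi$. By \eqref{cone} and $\beta(p-1)+n+1=p$ we have $-\Delta_p\phi\ge\kappa m^{p-1}s^{-p}\ge-\Delta_pw$ in $G$. For $\varepsilon>0$ the function $(w-\phi-\varepsilon)^+$ has compact support in $G$. We use it as a test function. The strict monotonicity of $\xi\mapsto|\xi|^{p-2}\xi$ shows that its gradient vanishes, so it is zero.
\end{proof}

\begin{Rem}
As $p\to\infty$ both $\beta$ and $\kappa^{1/p}$ tend to $1$. For $m=s=1$ the lemma then becomes the comparison of subsolutions of $\min\{|\grad w|-1,-\Delta_\infty w\}=0$ with $|x-z|$, on which the proof of Proposition 1 in \cite{EKNT} is based.
\end{Rem}

In the next lemma, part (ii) is a Harnack inequality derived from cones as in \cite{LM}, and part (iii) is a form of the classical Carleson estimate, see \cite{CFMS}. What matters here is that the constants depend on $n$ and $p$ only through $\beta$.

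\begin{Lem}\label{lem_tools}
Let $u$ be an eigenfunction of a bounded domain $D$ with eigenvalue $\lambda\le\kappa$. Put $v=u^-$, $M=\max u^+$ and $\delta(y)=\min\{1,\dist(y,\partial D)\}$.
\begin{itemize}
\item[(i)] If $z\in\R^n$, $v(z)=0$ and $0<s\le1$, then
\[
v(x)\le\Bigl(\frac{|x-z|}{s}\Bigr)^\beta\max_{\overline{B_s(z)}}v\qquad\mbox{in }B_s(z).
\]
\item[(ii)] If $y\in D$ and $|x-y|\le2^{-1/\beta}\delta(y)$, then $M+v(y)\le2\,(M+v(x))$.
\item[(iii)] Let $L,\gamma>0$. If $v\le L\delta^{-\gamma}$ in $D\cap B_2(x_0)$, then $v\le2^{3\gamma+\gamma^2/\beta}L$ in $\overline{B_{3/2}(x_0)}$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) Let $m$ be the maximum, which we may assume positive. In $G=\{v>0\}\cap B_s(z)$ we have $-\Delta_pv\le\kappa m^{p-1}$, and on $\partial G$ either $v=0$ or $|x-z|=s$. Lemma \ref{lem_comp} applies with $b=0$.

(ii) We may assume $v(y)>0$. Put $m=M+v(y)$ and $b=u(y)$, so that $b+m=M$. Since $-\Delta_pu\le\kappa M^{p-1}\le\kappa m^{p-1}$, Lemma \ref{lem_comp} applies to $u$ in $B_{\delta(y)}(y)\setminus\{y\}$ with $s=\delta(y)$. It gives $u(x)\le b+m/2=M-m/2$. Hence $m\le2(M-u(x))\le2(M+v(x))$.

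(iii) Let $y$ maximize $F(x)=(2-|x-x_0|)^\gamma v(x)$ over $\overline{B_2(x_0)}$. We may assume $F(y)>0$. With $r=(2-|y-x_0|)/4\le1/2$ we have $v\le2^\gamma v(y)$ in $\overline{B_{2r}(y)}$. If $\delta(y)<r$, we apply (i) with $s=r$ at a point of $\partial D$ nearest to $y$ and find $1\le2^\gamma(\delta(y)/r)^\beta$. So in any case $\delta(y)\ge2^{-\gamma/\beta}r$, and
\[
F(y)\le(4r)^\gamma L\,\delta(y)^{-\gamma}\le2^{2\gamma+\gamma^2/\beta}L .
\]
Finally $v\le2^\gamma F(y)$ in $\overline{B_{3/2}(x_0)}$.
\end{proof}

\section{In convex sets the nodal set reaches the boundary}\label{sec_convex}

In this section $\Omega$ is bounded, open and convex, and $p\ge5n$, so that $\beta\ge3/4$. After a dilation we may assume $\lambda_2(\Omega)=\kappa$. We fix a second eigenfunction $u$ with $\max u=1$, a maximum point $x_+$ and a minimum point $x_-$. We put $v=u^-$ and $d=\dist(\cdot,\partial\Omega)$, and recall that $d$ is concave in $\Omega$.

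The plan is to show that $u$ is positive in a unit ball which almost touches $\partial\Omega$. Near the point of almost contact, $v$ can live only in a thin gap between that ball and a supporting hyperplane. There it is too small to stop a cone from pushing the positivity of $u$ up to the boundary.

\begin{Lem}\label{lem_balls}
We have $u>0$ in $B_1(x_+)$ and $u<0$ in $B_1(x_-)$. Moreover, let $\sigma(t)=\bigl(e^3(1+1/t)\bigr)^t$. If $0<h\le1$ and $\sigma(n/p)<1+h^2/8$, then $d(x_+)<1+h$.
\end{Lem}

\begin{proof}
{\bf Step 1} If $v$ had a zero $z$ with $|x_--z|<1$, Lemma \ref{lem_tools}(i) with $s=1$ would give $v(x_-)<\max v$. So $u<0$ in $B_1(x_-)$, and the same argument for $-u$ gives $u>0$ in $B_1(x_+)$. In particular $d(x_\pm)\ge1$ and $\ell:=|x_+-x_-|\ge2$.

{\bf Step 2} Suppose that $\Omega$ contains two disjoint open balls of radius $R$. We use in (F2) the cones $(R-|x-y|)^+$, with $y$ the centre of either ball, and get
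\[
\kappa\le\frac{(p+1)\cdots(p+n)}{n!\,R^p}\le\Bigl(\frac{e(p+n)}{n}\Bigr)^nR^{-p}.
\]
Since $n/(p-1)\le1/2$ we have $\kappa\ge e^{-2n}$. Hence $R\le\sigma(n/p)$.

{\bf Step 3} Assume $d(x_+)\ge1+h$. Let $\nu=(x_+-x_-)/\ell$ and
\[
y_1=x_++\tfrac34h\,\nu,\qquad y_2=x_+-(2-\tfrac14h)\,\nu .
\]
Then $y_1\in\Omega$ and $d(y_1)\ge1+h/4$. The point $y_2$ lies on the segment $[x_+,x_-]$, so by concavity
\[
d(y_2)\ge1+h\Bigl(1-\frac{2-h/4}{\ell}\Bigr)\ge1+\frac{h^2}{8}.
\]
As $|y_1-y_2|=2+h/2$, the balls of radius $1+h^2/8$ about $y_1$ and $y_2$ are disjoint and contained in $\Omega$. This contradicts Step 2.
\end{proof}

We have no a priori bound for $\max v$ in terms of $\max u$. A local bound will be enough.

\begin{Lem}\label{lem_bound}
There is an absolute constant $K\ge1$ such that $v\le K$ in $\overline{B_{3/2}(x_+)}$.
\end{Lem}

\begin{proof}
Let $y\in\Omega\cap B_2(x_+)$ and $y_t=(1-t)y+tx_+$. The function $\delta=\min\{1,d\}$ is concave and $\delta(x_+)=1$. With $\delta_0=\delta(y)$ this gives
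\[
\delta(y_t)\ge(1-t)\delta_0+t\ge\tfrac12(\delta_0+t),\qquad 0\le t\le1 .
\]
Put $t_j=\min\{1,(17/16)^j\delta_0-\delta_0\}$ for $j\ge0$. Then
\[
|y_{t_{j+1}}-y_{t_j}|\le\tfrac18(\delta_0+t_j)\le\tfrac14\delta(y_{t_j})\le2^{-1/\beta}\delta(y_{t_j}).
\]
We reach $t_k=1$ for some $k\le1+\log(2/\delta_0)/\log(17/16)$. Since $(17/16)^{12}>2$ and $v(x_+)=0$, repeated use of Lemma \ref{lem_tools}(ii) yields
\[
1+v(y)\le2^k\le2^{13}\delta_0^{-12}.
\]
The claim follows from Lemma \ref{lem_tools}(iii) and $\beta\ge3/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_convex}]
Fix $\tau\in(0,1/20]$ with $28K\tau^{3/2}\le\tau/4$. Since $\sigma(t)\to1$ as $t\to0$, there is an absolute constant $C_0\ge5$ such that $\sigma(t)<1+\tau^4/8$ for $0<t\le1/C_0$. Let $p\ge C_0n$. By Lemma \ref{lem_balls},
\[
1\le\rho:=d(x_+)\le1+\tau^2 .
\]
Let $z$ be as in the theorem, $\nu=(x_+-z)/\rho$ and $y=z+\tau\nu$. Then $B_\tau(y)\subset B_\rho(x_+)\subset\Omega$. A supporting hyperplane of $\Omega$ at $z$ must be tangent to these balls, so
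\begin{equation}\label{halfspace}
(x-z)\cdot\nu\ge0\qquad\mbox{for all }x\in\overline\Omega .
\end{equation}

{\bf Step 1} $u(y)\ge\tau/4$.

We apply Lemma \ref{lem_comp} to $-u$ in $B_1(x_+)\setminus\{x_+\}$ with $m=s=1$ and $b=-1$. It gives $u(x)\ge1-|x-x_+|^\beta$ in that ball. Since $|y-x_+|=\rho-\tau\le1-\tau/2$, we get $u(y)\ge\beta\tau/2\ge\tau/4$.

{\bf Step 2} $v\le\tau/4$ in $\overline{B_{4\tau}(y)}$.

Let $x$ be a point of this ball with $v(x)>0$. Then $x\in\Omega$ and $|x-z|\le5\tau$. By \eqref{halfspace},
\[
|x-x_+|^2=|x-z|^2-2\rho\,(x-z)\cdot\nu+\rho^2\le\rho^2+25\tau^2 ,
\]
so that $1<|x-x_+|\le1+14\tau^2$. The point $z'\in\partial B_1(x_+)$ nearest to $x$ is a zero of $v$, and $|x-z'|\le14\tau^2$. Lemma \ref{lem_tools}(i) with $s=1/2$ and Lemma \ref{lem_bound} give
\[
v(x)\le K(28\tau^2)^\beta\le28K\tau^{3/2}\le\tau/4 .
\]

{\bf Step 3} $u>0$ in $B_\tau(y)$.

In $G=(\Omega\cap B_{4\tau}(y))\setminus\{y\}$ we compare $-u$ with
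\[
\phi(x)=\frac\tau4\Bigl(\Bigl(\frac{|x-y|}{\tau}\Bigr)^\beta-1\Bigr).
\]
This is the cone of Lemma \ref{lem_comp} with $s=4\tau$, $b=-\tau/4$ and $m=4^\beta\tau/4$. By Step 2,
\[
-\Delta_p(-u)\le\kappa v^{p-1}\le\kappa m^{p-1}\qquad\mbox{in }G .
\]
We check that $-u\le\phi$ on $\partial G$. At $y$ this is Step 1. On $\partial\Omega$ we have $|x-y|\ge\tau$, so $\phi\ge0=-u$. On $\partial B_{4\tau}(y)$ we have $\phi=(4^\beta-1)\tau/4\ge\tau/4\ge-u$ by Step 2. Hence $u\ge-\phi$ in $G$, and $-\phi>0$ in $B_\tau(y)$.

The ball $B_\tau(y)$ touches $\partial\Omega$ at $z$. Since $\rho-1<2\tau$, the balls $B_\tau(y)$ and $B_1(x_+)$ cover the segment $[x_+,z)$.
\end{proof}

\section{In star-shaped sets the nodal line can be closed}\label{sec_star}

Now $n=2$, $p>3$ is fixed, and we identify $\R^2$ with $\mathbb C$. We choose $\lambda_*$ with $\lambda_1(B_1)<\lambda_*<\lambda_2(B_1)$, and then $r_0<1<R_0$ so close to $1$ that
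\[
\lambda_1(B_{r_0})<\lambda_*<\lambda_1(B_{R_0}\setminus\overline{B_{r_0}}).
\]
For $N\ge2$ and $R>1$ consider the disc with $N$ radial slits
\[
\Omega_{N,R}=B_R\setminus\{re^{2\pi ij/N}:\ r\ge1,\ j=1,\dots,N\}.
\]
The function $R\mapsto\lambda_1(\Omega_{N,R}\setminus\overline{B_{r_0}})$ is continuous, as one sees by stretching the radial variable in $\{|x|\ge1\}$. It exceeds $\lambda_*$ at $R_0$. It tends to $0$ as $R\to\infty$, because the sectors between the slits contain larger and larger discs. So it equals $\lambda_*$ at some $R_N>R_0$. We put
\[
\Omega_N=\Omega_{N,R_N},\qquad A_N=\Omega_N\setminus\overline{B_{r_0}} .
\]
Both sets are connected. The first eigenfunctions of $B_{r_0}$ and $A_N$ are admissible in (F2), so
\begin{equation}\label{upper}
\lambda_2(\Omega_N)\le\lambda_*=\lambda_1(A_N).
\end{equation}
By (F1) we also have
\begin{equation}\label{strict}
\lambda_1(\Omega_N\setminus\overline{B_\rho})>\lambda_*\qquad\mbox{for }r_0<\rho<1 .
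\end{equation}

\begin{Prop}\label{prop_slit}
There are arbitrarily large $N$ for which no second eigenfunction of $\Omega_N$ has a zero in $\Omega_N\setminus B_{1-1/N}$.
\end{Prop}

As in \cite{HHN}, a disc is joined through many small openings to an outer region that carries the second eigenvalue. There the outer region is an annulus, which keeps one sign but creates holes. Here it is cut into $N$ sectors, and we have to prevent them from taking different signs. Near the tips of the slits the first eigenfunction of $A_N$ has a gradient of order $N$. For $p>3$ this makes a change of sign along the ring of tips more expensive than anything that can be gained inside the disc.

\begin{Lem}\label{lem_ring}
There are constants $1<a_1<a_2<2$ and $c>0$, and an infinite set of integers $N$, such that a suitably normalized positive first eigenfunction $U_N$ of $A_N$ satisfies
\[
c\le U_N\le\frac1c,\qquad|\grad U_N|\ge cN\qquad\mbox{in }\ T_N=\Bigl\{1-\frac{a_2}N\le|x|\le1-\frac{a_1}N\Bigr\}.
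\]
\end{Lem}

\begin{proof}
By (F1), $U_N$ is invariant under rotation by $2\pi/N$. We put $P_N(\xi)=U_N(1+\xi/N)$ and normalize by $P_N(-1)=1$. This is an eigenfunction of $D_N=N(A_N-1)$ with eigenvalue $\lambda_*N^{-p}$, which is at most $\kappa$ for large $N$. Thus Lemma \ref{lem_tools} applies to $u=-P_N$, with $v=P_N$ and $M=0$.

Every compact subset of the connected set
\[
D_\infty=\mathbb C\setminus\{\xi:\ \operatorname{Re}\xi\ge0,\ \operatorname{Im}\xi\in2\pi\mathbb Z\}
\]
lies in $D_N$ for large $N$. By part (ii) of Lemma \ref{lem_tools}, the $P_N$ are bounded above and away from zero on such sets. By (F3) a subsequence converges in $C^1_{loc}(D_\infty)$ to a positive $p$-harmonic function $P$ with $P(-1)=1$.

We claim that $P$ is not constant. For large $N$ we have $D_N\cap B_4=B_4\setminus[0,4)$. A point $y\in D_N\cap B_2$ can be joined to $-1$ in $O(1+\log(1/\delta(y)))$ steps of the size allowed in part (ii). To do so, move straight away from the nearest point of the slit until the distance is $1$, and then go around the tip. Hence $P_N\le L\delta^{-\gamma}$ in $D_N\cap B_2$, with $L$ and $\gamma$ independent of $N$. Part (iii) bounds $P_N$ uniformly in $B_{3/2}$, and part (i) with $z=0$ gives $P_N(\xi)\le L'|\xi|^\beta$ in $B_1$, with $L'$ independent of $N$. So $P(\xi)\to0$ as $\xi\to0$, which proves the claim.

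By (F4), $P$ has finitely many critical points in the rectangle $[-2,-1]\times[0,2\pi]$. We choose $1<a_1<a_2<2$ so that none lies in $[-a_2,-a_1]\times[0,2\pi]$. On a compact neighbourhood of this smaller rectangle $P$ and $|\grad P|$ are bounded above and away from zero, and so are $P_N$ and $|\grad P_N|$ for large $N$ in the subsequence. For such $N$ this neighbourhood contains the image under $x\mapsto N(x-1)$ of the part of $T_N$ with $0\le\arg x\le2\pi/N$. Rotation invariance completes the proof.
\end{proof}

\begin{Lem}\label{lem_inside}
There are $\rho_0\in(r_0,1)$ and $C$ such that for all $N$, all $\rho\in[\rho_0,1)$ and every second eigenfunction $u$ of $\Omega_N$,
\[
\max_{\overline{B_\rho}}|u|\le C\max_{\partial B_\rho}|u| .
\]
\end{Lem}

\begin{proof}
Otherwise there are radii $\rho_k\to1$, $\rho_k<1$, and second eigenfunctions $u_k$ of domains $\Omega_{N_k}$ with
\[
\max_{\overline{B_{\rho_k}}}|u_k|=1,\qquad\varepsilon_k:=\max_{\partial B_{\rho_k}}|u_k|\to0 .
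\]
By \eqref{upper} we may assume that $\mu_k:=\lambda_2(\Omega_{N_k})\to\mu\le\lambda_*$. Let $f_k=(u_k-\varepsilon_k)^+$ and $g_k=(-u_k-\varepsilon_k)^+$ in $B_{\rho_k}$, and extend both by zero. Testing the equation gives
\[
\int|\grad f_k|^p\,dx=\mu_k\int|u_k|^{p-1}f_k\,dx,
\]
and the same for $g_k$. So $f_k$ and $g_k$ are bounded in $W_0^{1,p}(B_1)$. Along a subsequence they converge weakly and uniformly to functions $f,g\ge0$ with
\[
fg=0,\quad\max(f+g)=1,\quad\int|\grad f|^p\le\mu\int f^p,\quad\int|\grad g|^p\le\mu\int g^p .
\]
Since $\mu<\lambda_2(B_1)$, (F2) shows that one of them vanishes, say $g$. Then $u_k\to f$ locally uniformly in $B_1$, and by (F3) $f$ is a nonnegative eigenfunction of $B_1$ with eigenvalue $\mu$. By (F1), $\mu=\lambda_1(B_1)$ and $f>0$ in $B_1$.

For large $k$ we therefore have $u_k>0$ in $\overline{B_{r_0}}$, so that $u_k^-\in W_0^{1,p}(A_{N_k})$. This gives $\mu_k=Q(u_k^-)\ge\lambda_*$, which contradicts $\mu_k\to\lambda_1(B_1)$.
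\end{proof}

The next lemma is Picone's identity \cite{AH} with a quadratic remainder. Such remainders are known, see \cite{PTT} and, with this constant, \cite{CH}. We include the short proof.

\begin{Lem}\label{lem_picone}
Let $U=U_N$, and let $f\in W_0^{1,p}(A_N)$ be nonnegative. For every compact $T\subset A_N$,
\[
\frac2p\int_TU^2|\grad U|^{p-2}\Bigl|\grad\Bigl(\frac fU\Bigr)^{p/2}\Bigr|^2dx\le\int|\grad f|^p\,dx-\lambda_*\int f^p\,dx .
\]
\end{Lem}

\begin{proof}
Since $U$ is positive and $C^1$ near $T$, both sides are continuous in $f\in W^{1,p}$, and we may assume $f\in C_c^\infty(A_N)$. Put $X=(f/U)\grad U$ and $Y=U\grad(f/U)$, so that $\grad f=X+Y$. Testing the equation for $U$ with $f^p/U^{p-1}$ shows that the right hand side equals
\[
\int\bigl(|X+Y|^p-|X|^p-p|X|^{p-2}X\cdot Y\bigr)\,dx .
\]
By convexity of $t\mapsto t^{p/2}$ the integrand is at least
\[
\frac p2|X|^{p-2}|Y|^2=\frac2p\,U^2|\grad U|^{p-2}\bigl|\grad(f/U)^{p/2}\bigr|^2.\qedhere
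\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_slit}]
Fix $r_0<r_1<r_2<1$ and a smooth function $\zeta$ with values in $[0,1]$, equal to $0$ in $\overline{B_{r_0}}$ and to $1$ outside $B_{r_1}$. Let $N$ be one of the integers in Lemma \ref{lem_ring}, so large that $1-2/N>\max\{r_2,\rho_0\}$. Let $u$ be a second eigenfunction of $\Omega_N$, and put
\[
S=\max_{\overline{B_{r_2}}}|u|,\qquad g_\pm=(u^\pm/U_N)^{p/2}.
\]
The constants $C$ below do not depend on $N$ or $u$. Note that $S>0$. Otherwise, by \eqref{upper}, both $u^+$ and $u^-$ would minimize $Q$ on $W^{1,p}_0(A_N)$, and (F1) would make both positive in $A_N$.

{\bf Step 1} The functions $g_\pm$ are almost constant on some circle.

Let $f=u^\pm$. By \eqref{upper} we have $\int|\grad f|^p\le\lambda_*\int f^p$. Caccioppoli's inequality for $u$ in $B_{r_2}$ gives $\int_{B_{r_1}}|\grad u|^p\le CS^p$. Hence
\[
\int|\grad(\zeta f)|^p\,dx-\lambda_*\int(\zeta f)^p\,dx\le\int_{B_{r_1}}\bigl(|\grad(\zeta f)|^p+\lambda_*f^p\bigr)\,dx\le CS^p .
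\]
We apply Lemma \ref{lem_picone} to $\zeta f$, which equals $f$ near $T_N$. With Lemma \ref{lem_ring} we obtain
\[
\int_{T_N}\bigl(|\grad g_+|^2+|\grad g_-|^2\bigr)\,dx\le CN^{2-p}S^p .
\]
The ring $T_N$ has width $(a_2-a_1)/N$. So it contains a circle $\Gamma=\partial B_\rho$ on which $g_\pm$ are absolutely continuous and
\[
\int_\Gamma\bigl(|\grad g_+|^2+|\grad g_-|^2\bigr)\,ds\le CN^{3-p}S^p .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{oscillation}
\osc_\Gamma g_\pm\le CN^{(3-p)/2}S^{p/2}.
\end{equation}

{\bf Step 2} $u$ has no zero on $\Gamma$.

Lemma \ref{lem_inside} gives $S\le C\max_\Gamma|u|$. Replacing $u$ by $-u$ if necessary, we have $S\le C\max_\Gamma u^-$. As $U_N\le1/c$ on $\Gamma$, this implies $\max_\Gamma g_-\ge S^{p/2}/C$. Since $p>3$, it follows from \eqref{oscillation} that $g_->0$ on all of $\Gamma$ once $N$ is large. That is, $u<0$ on $\Gamma$.

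{\bf Step 3} $u<0$ in $\Omega_N\setminus B_\rho$.

The restriction of $u^+$ to $\{|x|>\rho\}$ belongs to $W_0^{1,p}(\Omega_N\setminus\overline{B_\rho})$. If it were not zero, testing the equation with it would show that its Rayleigh quotient is $\lambda_2(\Omega_N)$. This is excluded by \eqref{upper} and \eqref{strict}. So $-u$ is nonnegative and $p$-superharmonic in the connected set $\Omega_N\setminus\overline{B_\rho}$. It is positive near $\Gamma$, hence everywhere in that set. Since $\rho<1-1/N$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_star}]
Fix $N$ as in Proposition \ref{prop_slit} with $\rho:=1-1/N>r_0$. For $k\ge1$ let
\[
\Omega^k=\bigl\{re^{i\theta}:\ 0\le r<R_N-(R_N-1)\cos^{2k}(N\theta/2)\bigr\}.
\]
These domains are star-shaped, have real analytic boundary, contain $B_1$ and increase to $\Omega_N$.

We have $\lambda_2(\Omega^k)\to\lambda_2(\Omega_N)$. Indeed, (F2) applied to the two parts of a second eigenfunction of $\Omega^k$ gives $\lambda_2(\Omega_N)\le\lambda_2(\Omega^k)$. Conversely, if $u$ is a second eigenfunction of $\Omega_N$ and $\varepsilon>0$ is small, the functions $(u^\pm-\varepsilon)^+$ are admissible in (F2) for $\Omega^k$ when $k$ is large, and their Rayleigh quotients tend to $\lambda_2(\Omega_N)$ as $\varepsilon\to0$.

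Suppose that for infinitely many $k$ some second eigenfunction $u_k$ of $\Omega^k$ has a zero in $\Omega^k\setminus B_\rho$. We normalize by $\max|u_k|=1$. Then the $u_k$ are bounded in $W_0^{1,p}(\Omega_N)$. A subsequence converges uniformly, and by (F3) in $C^1_{loc}(\Omega_N)$, to a second eigenfunction $u$ of $\Omega_N$. By Proposition \ref{prop_slit} we may assume that $u<0$ on $\partial B_\rho$. For large $k$ in the subsequence we then have $u_k<0$ on $\partial B_\rho$ and, by \eqref{upper} and \eqref{strict},
\[
\lambda_2(\Omega^k)<\lambda_1(\Omega_N\setminus\overline{B_\rho})\le\lambda_1(\Omega^k\setminus\overline{B_\rho}).
\]
The argument of Step 3 above now gives $u_k<0$ in $\Omega^k\setminus B_\rho$, a contradiction.

Thus for large $k$ the nodal set of every second eigenfunction of $\Omega^k$ lies in $B_\rho$, and $\overline{B_\rho}\subset\Omega^k$.
\end{proof}

\end{document}
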